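\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,cite,enumitem,geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Tc}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\ima}{Im}

\title[Ground states for the 3D magnetic NLS]{Uniqueness and stability of ground states for the 3D nonlinear Schr\"odinger equation with a constant magnetic field}
\author{Claude}
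\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the focusing nonlinear Schr\"odinger equation in $\R^3$ with a constant magnetic field. For every field strength, every admissible frequency and every energy-subcritical power, we prove that the ground state is unique up to phase shifts and magnetic translations, and that it is cylindrically symmetric and nondegenerate. The main step is a nondegeneracy argument for non-radial solutions, based on log-supermodularity and the FKG inequality. In the mass-subcritical and mass-critical cases, we deduce that normalized minimizers are unique and that every ground state standing wave is orbitally stable. In the mass-supercritical case, we prove strong instability on an explicit half-line of frequencies. For the corresponding masses, we raise the threshold for global existence versus blow-up to the energy of the magnetic ground state.
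\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the equation
\begin{equation}\label{NLS}
i\partial_tu+(\nabla+iA)^2u=-|u|^\alpha u,\qquad u|_{t=0}=u_0,\qquad (t,x)\in\R^+\times\R^3,
\end{equation}
where $0<\alpha<4$ and $A(x)=\frac b2(-x_2,x_1,0)$ with $b\neq0$. We write $x=(y,z)\in\R^2\times\R$, $\rho=|y|$, $\nabla_A=\nabla+iA$ and $H^1_A=\{f\in L^2:\nabla_Af\in L^2\}$, and we set
\[
M(f)=\|f\|_{L^2}^2,\qquad N(f)=\|f\|_{L^{\alpha+2}}^{\alpha+2},\qquad E(f)=\frac12\|\nabla_Af\|_{L^2}^2-\frac{N(f)}{\alpha+2}.
\]
T. Cazenave and M. J. Esteban \cite{CE} showed that \eqref{NLS} is locally well-posed in $H^1_A$, that $M$ and $E$ are conserved, and that a solution which stays bounded in $H^1_A$ is global. The equation is invariant under phase shifts and under the magnetic translations $\tau_af(x)=e^{iA(a)\cdot x}f(x+a)$. The orbit of $f$ is
\[
\Oc(f)=\{e^{i\theta}\tau_af:\theta\in\R,\ a\in\R^3\}.
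\]

The study of standing waves for \eqref{NLS} goes back to M. J. Esteban and P.-L. Lions \cite{EL}. V. D. Dinh \cite{Dinh} obtained ground states for all admissible frequencies, stable sets of normalized standing waves, a criterion for strong instability, and a threshold for global existence versus blow-up. Our purpose is to sharpen these results in three directions:
\begin{itemize}
\item We determine the set of ground states for all values of the parameters.
\item We identify the normalized minimizers and study the stability of individual standing waves.
\item We replace the non-magnetic threshold for blow-up by the magnetic one.
\end{itemize}

\subsection{Ground state standing waves}
The function $e^{i\omega t}\phi$ solves \eqref{NLS} when
\begin{equation}\label{ell}
-(\nabla+iA)^2\phi+\omega\phi-|\phi|^\alpha\phi=0 .
\end{equation}
Let $\Gc(\omega)$ be the set of ground states, that is, of non-zero solutions in $H^1_A$ with least action $S_\omega=E+\frac\omega2M$. Put
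\[
H_\omega(f)=\|\nabla_Af\|^2_{L^2}+\omega M(f),\qquad
\Lambda(\omega)=\inf_{f\ne0}\frac{H_\omega(f)}{\|f\|_{L^{\alpha+2}}^2},\qquad
d(\omega)=\frac{\alpha}{2(\alpha+2)}\Lambda(\omega)^{\frac{\alpha+2}\alpha}.
\]
The following is known from \cite{EL} and \cite[Theorem 1.16, Proposition 5.2, proof of Lemma 5.1]{Dinh}.

\begin{proposition}[\cite{EL,Dinh}]\label{prop-known}
Let $0<\alpha<4$ and $\omega>-|b|$. Then $\Lambda(\omega)>0$. The set $\Gc(\omega)$ is not empty and consists of the minimizers $\phi$ for $\Lambda(\omega)$ with $H_\omega(\phi)=N(\phi)$. They have action $d(\omega)$, are bounded, vanish at infinity and satisfy $e^{\delta|x|}\phi\in L^2$ for some $\delta>0$. If $H_\omega(f_n)$ and $N(f_n)$ both tend to $\Lambda(\omega)^{(\alpha+2)/\alpha}$, then, up to a subsequence and magnetic translations, $f_n$ converges in $H^1_A$ to a ground state.
\end{proposition}

D. Bonheure, M. Nys and J. Van Schaftingen \cite{BNV} proved that ground states are unique and symmetric when $\omega>0$ and $|b|/\omega$ is small, and they left open the case of arbitrary fields. Our main result settles this question in three dimensions.

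\begin{theorem}\label{theo-unique}
Let $b\ne0$, $0<\alpha<4$ and $\omega>-|b|$. There is a positive function $\phi_\omega=\phi_\omega(\rho,|z|)$, strictly decreasing in both variables, such that:
\begin{itemize}[leftmargin=7mm]
\item[(1)] $\Gc(\omega)=\Oc(\phi_\omega)$.
\item[(2)] The kernel of $S_\omega''(\phi_\omega)$ in $H^1_A$ is the real span of $i\phi_\omega$ and $\partial_j\phi_\omega+i(A(e_j)\cdot x)\phi_\omega$, $j=1,2,3$.
\item[(3)] The map $\omega\mapsto\phi_\omega$ is of class $C^1$ from $(-|b|,\infty)$ to $H^1_A$.
\end{itemize}
\end{theorem}

\begin{remark}
The function $\phi_\omega$ solves the equation with partial confinement
\begin{equation}\label{conf-b}
-\Delta\phi+\tfrac{b^2}4\rho^2\phi+\omega\phi=\phi^{\alpha+1}
\end{equation}
studied in \cite{BBJV}. We show that it is the only positive solution of \eqref{conf-b} in the energy space that depends only on $(\rho,|z|)$ and has Morse index one. To our knowledge, uniqueness for \eqref{conf-b} was known only for $\omega$ large or close to $-|b|$, see \cite{HJ,SH,Zhong}.
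\end{remark}

\begin{remark}
Equation \eqref{conf-b} does not reduce to an ODE, so the oscillation arguments used for radial ground states are unavailable. We replace them by three observations. First, the solution is log-supermodular in $(\rho,|z|)$, by a maximum principle in $\R^6$. Second, as a consequence, a non-trivial symmetric kernel of the linearized operator would contain a function whose quotient by the first eigenfunction is monotone in both variables. Third, the FKG inequality, applied along a semigroup, shows that such a function violates the orthogonality relations that come from scaling. Uniqueness then follows by continuation, as in R. L. Frank and E. Lenzmann \cite{FL}. The reduction of \eqref{ell} to \eqref{conf-b} rests on a rearrangement inequality of L. Erd\H os \cite{Erdos}.
\end{remark}

\subsection{Normalized standing waves}
We say that $\phi_\omega$ is orbitally stable if, for every $\eps>0$, all data close enough to $\phi_\omega$ in $H^1_A$ give global solutions that stay within distance $\eps$ of $\Oc(\phi_\omega)$. For $c,m>0$, let $\Mc(c)$ be the set of minimizers of $E$ on $\{M=c\}$, and $\Mc^m(c)$ the set of minimizers of $E$ on $\{M=c,\ \|\nabla_Af\|^2_{L^2}\le m\}$. Let $Q$ be the positive radial solution of $-\Delta Q+Q=Q^{\alpha+1}$ in $H^1(\R^3)$.

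It was proved in \cite{EL,CE,Dinh} that $\Mc(c)$ is non-empty and stable \emph{as a set} if $\alpha<\frac43$, or if $\alpha=\frac43$ and $c<M(Q)$. The same is proved in \cite{Dinh} for $\Mc^m(c)$ if $\alpha>\frac43$ and $c$ is small. We show that each of these sets is a single orbit.

\begin{theorem}\label{theo-sub}
Let $0<\alpha\le\frac43$. Then $\frac d{d\omega}M(\phi_\omega)>0$ and $\phi_\omega$ is orbitally stable for every $\omega>-|b|$. The map $\omega\mapsto M(\phi_\omega)$ has range $(0,\infty)$ if $\alpha<\frac43$, and $(0,M(Q))$ if $\alpha=\frac43$. If $c=M(\phi_\omega)$, then $\Mc(c)=\Oc(\phi_\omega)$.
\end{theorem}

\begin{theorem}\label{theo-super}
Let $\frac43<\alpha<4$. Then $\phi_\omega$ is orbitally stable if $\frac d{d\omega}M(\phi_\omega)>0$, which holds for $\omega$ close to $-|b|$. It is unstable if $\frac d{d\omega}M(\phi_\omega)<0$. For each $m>0$ and all sufficiently small $c>0$, we have $\Mc^m(c)=\Oc(\phi_\omega)$ for exactly one $\omega$.
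\end{theorem}

\subsection{Global existence and finite time blow-up}
Let $\Sigma=\{f\in H^1:|x|f\in L^2\}$, $\sigma_c=\frac{4-\alpha}{3\alpha-4}$, and
\[
E^0(f)=\frac12\|\nabla f\|_{L^2}^2-\frac{N(f)}{\alpha+2},\qquad E_0(f)=E^0(f)+\frac{b^2}8\|\rho f\|^2_{L^2}.
\]
For $\frac43<\alpha<4$, \cite[Theorem 1.8]{Dinh} decides between global existence and blow-up for data in $\Sigma$ with
$E_0(u_0)M(u_0)^{\sigma_c}<E^0(Q)M(Q)^{\sigma_c}$. The right-hand side does not depend on the field. Set
\[
\omega_0=|b|\max\Big\{0,\ \frac{4(4-\alpha)}{3\alpha(3\alpha-4)}-1\Big\}.
\]

\begin{theorem}\label{theo-dyn}
Let $\frac43<\alpha<4$ and $\omega\ge\omega_0$. Let $u_0\in\Sigma$ satisfy $M(u_0)=M(\phi_\omega)$ and $E_0(u_0)<E(\phi_\omega)$. Then $N(u_0)\ne N(\phi_\omega)$, and:
\begin{itemize}[leftmargin=7mm]
\item[(1)] If $N(u_0)<N(\phi_\omega)$, the solution to \eqref{NLS} is global.
\item[(2)] If $N(u_0)>N(\phi_\omega)$, the solution to \eqref{NLS} blows up in finite time.
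\end{itemize}
Moreover, $\phi_\omega$ is strongly unstable, that is, it is a limit in $\Sigma$ of data that blow up in finite time, and
\begin{equation}\label{better}
E(\phi_\omega)M(\phi_\omega)^{\sigma_c}>E^0(Q)M(Q)^{\sigma_c}.
\end{equation}
\end{theorem}

\begin{remark}
Since $M(\phi_\omega)\to0$ as $\omega\to\infty$, the theorem covers every mass in $(0,M(\phi_{\omega_0})]$. The level is sharp: it is the energy of a global solution which is a limit of blow-up data. Strong instability was obtained in \cite[Theorem 1.17]{Dinh} under an implicit condition on the ground state, which we verify for all $\omega\ge\omega_0$. Note that $\omega_0=0$ when $\alpha\ge\frac{4+4\sqrt{10}}9$, which includes the cubic equation. This exponent already appears in \cite{Fuk} for the harmonic potential.
\end{remark}

\begin{remark}
For $\alpha>\frac43$ our description of the dynamics is incomplete. We expect $\frac d{d\omega}M(\phi_\omega)$ to change sign exactly once, but we do not prove this (see \cite{SS} for the analogous open problem with an isotropic trap). We do not improve the threshold of \cite{Dinh} for masses above $M(\phi_{\omega_0})$. We also do not exclude positive solutions of \eqref{conf-b} with higher Morse index.
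\end{remark}

We mention some related work. The numbers $\Lambda(\omega)$ are the best constants in the magnetic interpolation inequalities of \cite{DELL}, so Theorem \ref{theo-unique} identifies their optimizers for constant fields in $\R^3$. Uniqueness at small mass for magnetic Gross--Pitaevskii equations is proved in \cite{AGLM}. For the nonlocal magnetopolaron model, weak fields are treated in \cite{GWY}. Axial symmetry for that model is the subject of the preprint \cite{WZ}, which also refers to \cite{Erdos} and may overlap in method with our Section \ref{S4}. For partial confinement, see \cite{CWZZ} for the symmetry of positive solutions, \cite{JS} for mountain pass solutions, and \cite{AC} for dynamics below the ground state.

Section \ref{S2} collects preliminary material. In Section \ref{S3} we prove nondegeneracy and uniqueness for \eqref{conf-b}, and in Section \ref{S4} we prove Theorem \ref{theo-unique}. Theorems \ref{theo-sub} and \ref{theo-super} are proved in Section \ref{S5}, and Theorem \ref{theo-dyn} in Section \ref{S6}.

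\section{Preliminaries}\label{S2}

By scaling and the reflection $x_2\mapsto-x_2$, we assume from now on that $b=2$, so that $\omega>-2$. With $\vartheta$ the polar angle of $y$,
\[
-(\nabla+iA)^2=\Hc-2i\partial_\vartheta,\qquad \Hc=-\Delta+\rho^2\ge2 .
\]
The transverse part $-\Delta_y+\rho^2$ has lowest eigenvalue $2$, with eigenfunction $G=e^{-\rho^2/2}$. Let $X$ be the space of real $f\in H^1$ with $\rho f\in L^2$. For $f\in X$ we have $\|\nabla_Af\|^2_{L^2}=\scal{\Hc f,f}$. The subspaces of real functions of $(\rho,|z|)$ are denoted by $X_s$ and $L^2_s$. We regard their elements as functions on $\Pi=(0,\infty)^2$, and ``monotone'' refers to both variables unless one is specified. We write $f_\pm=\max\{\pm f,0\}$.

Let $0\le U\in L^{(\alpha+2)/\alpha}\cap L^\infty$, $U\ne0$. Since $\frac{\alpha+2}{\alpha}>\frac32$, multiplication by $U$ is relatively form compact, so the spectrum of $\Hc+\omega-U$ below $\omega+2$ is discrete. It is not empty, as one sees by testing with $G(y)e^{-\lambda z^2}$ for small $\lambda$. The lowest eigenvalue is simple, and its eigenfunction is positive and has the symmetries of $U$.

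In Sections \ref{S2} and \ref{S3}, $u$ denotes a positive solution in $X$ of
\begin{equation}\label{conf}
\Hc u+\omega u=u^{\alpha+1}.
\end{equation}
By standard elliptic and Agmon estimates, $u$ is smooth, $|\nabla u|\le C(1+\rho)u$, and $u,\nabla u,\nabla^2u$ decay exponentially. Put
\[
L=\Hc+\omega-(\alpha+1)u^\alpha,\qquad L_-=\Hc+\omega-u^\alpha .
\]
Then $L_-\ge0$ and $\ker L_-=\R u$. Both operators are essentially self-adjoint on $C_c^\infty$, so $f\in L^2$ is in their domain as soon as $Lf\in L^2$.

\begin{lemma}\label{lem-id}
Let $\Theta=\omega+2\rho^2$, $\psi=x\cdot\nabla u+\frac2\alpha u$ and $\kappa=\frac{4-\alpha}{2(\alpha+2)}>0$. Then
\begin{equation}\label{id}
Lu=-\alpha u^{\alpha+1},\qquad Lu_z=0,\qquad L\partial_1u=-2x_1u,\qquad L\psi=-2\Theta u,
\end{equation}
and
\begin{equation}\label{poho}
\int\Theta u^2=\kappa N(u).
\end{equation}
\end{lemma}
\begin{proof}
The first three identities are immediate. For the fourth, differentiate at $\lambda=1$ the equation satisfied by $\lambda^{2/\alpha}u(\lambda x)$. Then \eqref{poho} is the identity $\scal{L\psi,u}=\scal{\psi,Lu}$.
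\end{proof}

\begin{lemma}\label{lem-comp}
A sequence of nonnegative, nonincreasing functions of $(\rho,|z|)$ that is bounded in $H^1$ is relatively compact in $L^{\alpha+2}$.
\end{lemma}
\begin{proof}
By monotonicity, the $L^2$ norm of each function on a unit cube at distance $R$ from the origin is $O(R^{-1/2})$. If $f_n\rightharpoonup f$, Rellich's theorem then shows that $f_n-f\to0$ in $L^2$ uniformly over all unit cubes. We conclude by the vanishing lemma of \cite[Part II, Lemma I.1]{Lions}.
\end{proof}

Let $\wedge$ and $\vee$ denote the componentwise minimum and maximum on $\Pi$. For nonnegative functions, we write $f\preceq g$ if
\[
f(p)g(p')\le f(p\wedge p')\,g(p\vee p')\qquad\text{for all }p,p'\in\Pi .
\]
Thus $f\preceq f$ means that $f$ is log-supermodular. We use the four functions theorem \cite[Theorem 2.1]{KR}: if $f_1,\dots,f_4\ge0$ satisfy $f_1(p)f_2(p')\le f_3(p\wedge p')f_4(p\vee p')$ for all $p,p'$, then $\int f_1\int f_2\le\int f_3\int f_4$ for every $\sigma$-finite product measure.

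\begin{lemma}\label{lem-order}
\begin{itemize}[leftmargin=7mm]
\item[(1)] If $f\preceq g$ and $g>0$, then $f/g$ is nonincreasing.
\item[(2)] If $g\preceq g$ and $F\ge0$ is nonincreasing, then $Fg\preceq g$.
\item[(3)] If $f_1\preceq g_1$ and $f_2\preceq g_2$, then $f_1f_2\preceq g_1g_2$.
\item[(4)] If $f,g\in L^2_s$ and $f\preceq g$, then $e^{-t\Hc}f\preceq e^{-t\Hc}g$ for $t>0$.
\end{itemize}
\end{lemma}
\begin{proof}
Items (1)--(3) follow from the definition. By Mehler's formula, the kernel $k$ of $e^{-t\Hc}$ on $L^2_s$ is a product of positive functions of one variable and of
\[
I_0(\rho\rho'/\sinh2t)\cosh(zz'/2t).
\]
Both $I_0$ and $\cosh$ are power series with nonnegative coefficients, so $\log I_0(e^s)$ and $\log\cosh(e^s)$ are convex in $s$. It follows that $k(p,r)k(p',r')\le k(p\wedge p',r\wedge r')k(p\vee p',r\vee r')$. Now apply the four functions theorem to $k(p,\cdot)f$, $k(p',\cdot)g$, $k(p\wedge p',\cdot)f$ and $k(p\vee p',\cdot)g$.
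\end{proof}

We also need the FKG inequality \cite{FKG} in the plane, with its equality cases.

\begin{lemma}\label{lem-FKG}
Let $\nu$ be a probability measure on $\Pi$ with a continuous, positive, log-supermodular density. Let $F$ be nonincreasing and $\chi$ nondecreasing, with $F,\chi,F\chi\in L^1(\nu)$. Then $\Cov_\nu(F,\chi)\le0$.

Suppose that equality holds. If $\chi$ is strictly increasing in $\rho$, then $F$ depends only on $z$. If $\chi$ is strictly increasing in both variables, then $F$ is constant.
\end{lemma}
\begin{proof}
Assume first that $F$ and $\chi$ are bounded. Let $\nu_z$ be the conditional law of $\rho$ given $z$. For $z<z'$, the density $d\nu_{z'}/d\nu_z$ is nondecreasing. Hence $\bar F(z)=\int F(\cdot,z)\,d\nu_z$ is nonincreasing. Likewise $\bar\chi$ is nondecreasing, and strictly so if $\chi$ is strictly increasing in $z$. We have
\[
\Cov_\nu(F,\chi)=\int\Cov_{\nu_z}(F(\cdot,z),\chi(\cdot,z))\,d\nu+\Cov_\nu(\bar F,\bar\chi),
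\]
and all assertions follow from Chebyshev's inequality in one variable.

In general, the inequality follows by truncation. For the equality cases, write $F=\arctan F+(F-\arctan F)$, and similarly for $\chi$. The four resulting covariances are nonpositive, so the one between the bounded parts vanishes.
\end{proof}

\section{Nondegeneracy and uniqueness for the confined equation}\label{S3}

We call $u$ an \emph{index one solution} if $u\in X_s$ is a positive solution of \eqref{conf} and $L$, acting on $L^2(\R^3)$, has exactly one negative eigenvalue $\mu$. We denote by $\xi>0$ the normalized eigenfunction. Thus $\xi\in X_s$ and $L\ge0$ on $\xi^\perp$. For functions $f$ of $(\rho,z)$, we define $L^{(m)}$ by $L(fe^{im\vartheta})=(L^{(m)}f)e^{im\vartheta}$, and $L_-^{(m)}$ in the same way.

\begin{lemma}\label{lem-mono}
Let $u$ be an index one solution. Then $\scal{Lf,f}\ge0$ if $f\in X$ vanishes for $z\le0$, and $L^{(m)}\ge0$ for $m\ge1$. Moreover, $u_z<0$ for $z>0$, $u_\rho<0$ for $\rho>0$, and
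\[
\ker L=\R u_z\oplus(\ker L\cap L^2_s).
\]
\end{lemma}
\begin{proof}
Functions that are odd in $z$, and functions of the form $f\cos m\vartheta$ with $m\ge 1$, are orthogonal to $\xi$. This gives the first two claims.

If $w\in\ker L\setminus\{0\}$ is odd in $z$, then $|w|\operatorname{sgn}z\in\xi^\perp$ also annihilates the quadratic form, so it lies in $\ker L$. By the strong maximum principle, $w$ has no zero in $\{z>0\}$. Hence the odd part of the kernel is $\R u_z$, and $u_z<0$ for $z>0$.

By \eqref{id}, $L^{(1)}u_\rho=-2\rho u$. Testing with $(u_\rho)_+$ gives $u_\rho\le0$, and the strong maximum principle gives $u_\rho<0$. Finally, let $L^{(m)}f=0$ with $f$ real and $m\ge1$. Then $\scal{L^{(1)}|f|,|f|}\le0$, so $L^{(1)}|f|=0$. Pairing with $u_\rho$ yields $\int\rho u|f|=0$, that is, $f=0$.
\end{proof}

\begin{lemma}\label{lem-MTP}
Let $u$ be an index one solution. Then $u$ and $e^{tu^\alpha}$, $t\ge0$, are log-supermodular.
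\end{lemma}
\begin{proof}
By the convexity of $s\mapsto e^{\alpha s}$, we have
\begin{equation}\label{elem}
0<r_2\le r_3,r_4\le r_1\ \text{ and }\ r_3r_4\le r_1r_2\quad\Longrightarrow\quad r_3^\alpha+r_4^\alpha\le r_1^\alpha+r_2^\alpha .
\end{equation}
So it suffices to treat $u$. On $\R^6$, set
\[
u_1=u(y,z),\quad u_2=u(y',z'),\quad u_3=u(y,z'),\quad u_4=u(y',z),\qquad\Omega=u_1u_2-u_3u_4 .
\]
We must show that $\Omega\ge0$ in $D=\{|y|<|y'|,\ |z|<z'\}$. Note that $\Omega=0$ on $\partial D$, and that $u_2\le u_3,u_4\le u_1$ in $D$ by Lemma \ref{lem-mono}. The operator $\mathbb H=-\Delta_{\R^6}+|y|^2+|y'|^2+2\omega$ is invariant under the exchange of $z$ and $z'$. Therefore
\[
\mathbb H\Omega=(u_1^\alpha+u_2^\alpha)u_1u_2-(u_3^\alpha+u_4^\alpha)u_3u_4 .
\]
At a point of $D$ where $\Omega<0$, let $r=u_1u_2/u_4\in[u_2,u_3)$. By \eqref{elem}, $r^\alpha+u_4^\alpha\le u_1^\alpha+u_2^\alpha$. Hence
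\[
\mathbb H\Omega\ge-u_4(u_3^{\alpha+1}-r^{\alpha+1})-u_4^{\alpha+1}(u_3-r)\ge\big((\alpha+1)u_3^\alpha+u_4^\alpha\big)\Omega .
\]
Testing with $Z=\Omega_-\mathbf 1_D$, we obtain
\[
\scal{L_{(y,z')}Z,Z}+\scal{(L_-)_{(y',z)}Z,Z}\le0,
\]
where the subscripts indicate the variables on which the operators act. The first term is nonnegative by Lemma \ref{lem-mono}, because $Z=0$ for $z'\le0$. The second is nonnegative as well, so it vanishes. Thus, for almost every $(y,z')$, the function $Z$ is a multiple of $u(y',z)$. Since $Z=0$ for $|z|>z'$, we get $Z=0$.
\end{proof}

For $\zeta>0$, let $\mathcal C_\zeta$ be the set of $w\in L^2_s$ such that $w/\zeta$ is nonincreasing. It is a closed convex cone.

\begin{lemma}\label{lem-cone}
Let $u$ be an index one solution. Then $\xi$ is log-supermodular and $\xi/u$ is nonincreasing. Moreover, for $t\ge0$,
\[
e^{-tL_-}\mathcal C_u\subset\mathcal C_u,\qquad e^{-tL}\mathcal C_\xi\subset\mathcal C_\xi .
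\]
\end{lemma}
\begin{proof}
Let $T_\lambda=\Hc+\omega-\lambda u^\alpha$. For $\lambda\ge\lambda'\ge0$, Lemmas \ref{lem-MTP} and \ref{lem-order}(2) give $e^{t\lambda u^\alpha}\preceq e^{t\lambda'u^\alpha}$. By Lemma \ref{lem-order}(3), (4) and Trotter's formula,
\begin{equation}\label{trotter}
f\preceq g\quad\Longrightarrow\quad e^{-tT_\lambda}f\preceq e^{-tT_{\lambda'}}g .
\end{equation}
Here we use that $\preceq$ passes to $L^2$ limits when the limits are continuous.

Take $f=g=u$, $\lambda=\alpha+1$ and $\lambda'\in\{1,\alpha+1\}$. Since $e^{-t(L-\mu)}u\to\scal{u,\xi}\xi$ as $t\to\infty$, we find $\xi\preceq u$ and $\xi\preceq\xi$.

Now let $(T,\zeta)$ be $(L_-,u)$ or $(L-\mu,\xi)$, so that $e^{-tT}\zeta=\zeta$. If $F\ge0$ is bounded and nonincreasing, then $F\zeta\preceq\zeta$. By \eqref{trotter}, $e^{-tT}(F\zeta)\preceq\zeta$, so $e^{-tT}(F\zeta)\in\mathcal C_\zeta$. The general case follows by adding constants to $F$ and by truncation.
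\end{proof}

\begin{proposition}\label{prop-nondeg}
If $u$ is an index one solution, then $\ker L=\R u_z$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem-mono}, we have to show that the orthogonal projection $P_0$ onto $\ker L\cap L^2_s$ is zero. Assume that it is not.

{\bf Step 1. A monotone element of the kernel.} The functions $w=\xi\mathbf 1_{(0,r)\times(0,s)}\in\mathcal C_\xi$ span a dense subspace of $L^2_s$. Hence $v=P_0w\ne0$ for one of them. Since $L\ge0$ on $\xi^\perp$, Lemma \ref{lem-cone} gives
\[
v=\lim_{t\to\infty}e^{-tL}\big(w-\scal{w,\xi}\xi\big)\in\mathcal C_\xi .
\]
So $F=v/\xi$ is nonincreasing. It is not constant, because $v\perp\xi$.

{\bf Step 2. The contradiction.} Let
\[
h=(\Theta-\kappa u^\alpha)u,\qquad J(t)=\scal{e^{-tL_-}h,v}.
\]
By \eqref{id}, $v$ is orthogonal to $u^{\alpha+1}$ and to $\Theta u$, so $J(0)=0$. By \eqref{poho}, $h\perp u=\ker L_-$, so $J(t)\to0$ as $t\to\infty$.

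Since $\kappa>0$, the function $\chi_0=h/u$ is strictly increasing in both variables. By Lemma \ref{lem-cone}, $\chi_t=u^{-1}e^{-tL_-}h$ is nondecreasing for all $t\ge0$. Let $\nu$ be the probability measure proportional to $\xi u^{\alpha+1}dx$. Its density is log-supermodular. The functions $F$, $\chi_t$ and $F\chi_t$ are $\nu$-integrable by the Cauchy--Schwarz inequality, and $\int F\,d\nu=0$ because $v\perp u^{\alpha+1}$. As $L_-v=\alpha u^\alpha v$, we have
\[
J'(t)=-\alpha\int u^\alpha v\,e^{-tL_-}h\,dx=-\alpha\scal{\xi,u^{\alpha+1}}\Cov_\nu(F,\chi_t).
\]
By Lemma \ref{lem-FKG}, $J'\ge0$ on $[0,\infty)$ and $J'(0)>0$. This contradicts $J(0)=J(\infty)=0$.
\end{proof}

\begin{proposition}\label{prop-unique}
For each $\omega_1>-2$ there is at most one index one solution. It lies on a $C^1$ branch $\omega\mapsto u_\omega\in X_s$ of index one solutions, defined on an open interval containing $[\omega_1,\infty)$. Moreover,
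\begin{equation}\label{limQ}
U_\omega:=\omega^{-1/\alpha}u_\omega(\cdot/\sqrt\omega)\to Q\quad\text{in }H^1\text{ as }\omega\to\infty .
\end{equation}
\end{proposition}
\begin{proof}
{\bf Step 1. Continuation.} The map $(f,\omega)\mapsto\Hc f+\omega f-f_+^{\alpha+1}$ is $C^1$ from $X_s\times(-2,\infty)$ to $X_s^*$. At an index one solution, its derivative in $f$ is Fredholm of index zero, and it is injective by Proposition \ref{prop-nondeg}. The implicit function theorem gives a locally unique $C^1$ branch of solutions $u_\omega$, which are positive by the maximum principle. The min-max values $\mu_j$ of $L$ depend continuously on $(u,\omega)$, and initially $\mu_1<0=\mu_2<\mu_3$. Since $\partial_zu_\omega$ remains in the kernel, the index remains one.

Along the branch, $s(\omega)=S_\omega(u_\omega)=\frac\alpha{2(\alpha+2)}N(u_\omega)$ satisfies $s'=\frac12M(u_\omega)$. Also
\begin{equation}\label{MN}
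(\omega+2)M(u_\omega)\le H_\omega(u_\omega)=N(u_\omega).
\end{equation}
By Gronwall's lemma, $u_\omega$ stays bounded in $X$ on bounded intervals to the right of $\omega_1$. In addition, $N(u_\omega)\ge\Lambda(\omega_1)^{(\alpha+2)/\alpha}$ there. At a finite right endpoint, Lemma \ref{lem-comp} gives a subsequence that converges in $L^{\alpha+2}$, hence in $X$ by \eqref{conf}. The limit is an index one solution, so the branch continues. Thus it extends to $[\omega_1,\infty)$.

{\bf Step 2. The limit $\omega\to\infty$.} By \eqref{poho}, $\omega s'\le\frac\kappa2N(u_\omega)=\frac{4-\alpha}{2\alpha}s$. So $s(\omega)\le C\omega^{(4-\alpha)/(2\alpha)}$ for large $\omega$, which means that $N(U_\omega)$ is bounded. We have
\[
-\Delta U_\omega+\omega^{-2}\rho^2U_\omega+U_\omega=U_\omega^{\alpha+1},\qquad\|U_\omega\|_{H^1}^2\le N(U_\omega).
\]
Hence $U_\omega$ is bounded in $H^1$, and by Sobolev's inequality it is bounded away from zero in $L^{\alpha+2}$. By Lemma \ref{lem-comp}, subsequences converge in $L^{\alpha+2}$ to even positive solutions of $-\Delta U+U=U^{\alpha+1}$. The only such solution is $Q$ \cite{GNN,Kwong}. Since $\limsup\|U_\omega\|^2_{H^1}\le N(Q)=\|Q\|^2_{H^1}$, we obtain \eqref{limQ}.

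{\bf Step 3. Uniqueness.} Two distinct index one solutions at $\omega_1$ give two branches, which never meet by local uniqueness. Let $U_\omega$ and $\tilde U_\omega$ be their rescalings, and let $W_\omega$ be the multiple of $U_\omega-\tilde U_\omega$ normalized by
\[
1=\|W_\omega\|_{H^1}^2+\omega^{-2}\|\rho W_\omega\|_{L^2}^2=\int c_\omega W_\omega^2,\qquad c_\omega=\frac{U_\omega^{\alpha+1}-\tilde U_\omega^{\alpha+1}}{U_\omega-\tilde U_\omega}.
\]
We have $c_\omega\to(\alpha+1)Q^\alpha$ in $L^{(\alpha+2)/\alpha}$. So any weak limit of $W_\omega$ is a non-zero even element of the kernel of $-\Delta+1-(\alpha+1)Q^\alpha$. This is impossible, because that kernel is spanned by the odd functions $\partial_jQ$ \cite[Lemma 2.1]{CGNT}.
\end{proof}

\section{Symmetry and uniqueness of ground states}\label{S4}

The next lemma is a form of the inequality of Erd\H os \cite{Erdos}. We give a proof, since we need the equality case.

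\begin{lemma}\label{lem-Erdos}
Let $f\in H^1_A(\R^2)$, and let $q$ be the symmetric decreasing rearrangement of $|f|$. Then
\begin{equation}\label{Erdos}
\int_{\R^2}|\nabla_Af|^2\ge\int_{\R^2}\big(2q^2+(q_\rho+\rho q)_-^2\big).
\end{equation}
If equality holds, $f$ vanishes at infinity and $q_\rho+\rho q<0$ a.e., then $|f|$ is a translate of $q$.
\end{lemma}
\begin{proof}
For a Borel function $\sigma:(0,\infty)\to[0,1]$, set $\Psi(t)=\int_0^ts\sigma(s)\,ds$ and $\Gamma(t)=\int_0^t\sqrt{1-\sigma^2}\,ds$. Write $\nabla_A=(D_1,D_2)$. On $\{f\ne0\}$, define the real field $a$ by $\bar f\nabla_Af/|f|=\nabla|f|+i|f|a$. Then
\[
|\nabla_Af|^2=|\nabla|f||^2+|f|^2|a|^2,\qquad\ima(\overline{D_1f}D_2f)=|f|\,\nabla|f|\times a .
\]
Suppose that $f\in C_c^\infty$ and $\sigma\in C_c(0,\infty)$. Then $\curl a=2$ on $\{f\ne0\}$, and $\int\curl(\Psi(|f|)a)=0$ reads
\[
\int_{\{f\neq0\}}\sigma(|f|)\ima(\overline{D_1f}D_2f)=-2\int\Psi(|f|).
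\]
This identity extends to all $f\in H^1_A$ by density, and then to all $\sigma$ by the monotone class theorem. Using $2\sigma|\nabla|f||\,|fa|\le\sigma^2|\nabla|f||^2+|fa|^2$ and then the P\'olya--Szeg\H o inequality, we get
\begin{equation}\label{PS}
\int|\nabla_Af|^2\ge\int\big(|\nabla\Gamma(|f|)|^2+4\Psi(|f|)\big)\ge\int\big(|\nabla\Gamma(q)|^2+4\Psi(q)\big).
\end{equation}
After an integration by parts, the last integral equals $\int\big((1-\sigma(q)^2)q_\rho^2+2\sigma(q)\rho q|q_\rho|\big)$.

A radius $\rho$ with $q_\rho(\rho)<0$ is determined by the value $q(\rho)$. We may therefore choose $\sigma$ so that $\sigma(q)=\min\{1,\rho q/|q_\rho|\}$ at these radii. The integrand becomes $2\rho q|q_\rho|+(q_\rho+\rho q)_-^2$. Since $\int2\rho q|q_\rho|=2\int q^2$, this proves \eqref{Erdos}.

Under the additional assumptions, $\Gamma$ is strictly increasing on the range of $q$, $\nabla\Gamma(q)\neq0$ a.e., and the second inequality in \eqref{PS} is an equality. Recall the theorem of Brothers and Ziemer \cite{BZ}: a compactly supported function $g\ge0$ with $\|\nabla g\|_{L^2}=\|\nabla g^*\|_{L^2}$ is a translate of its rearrangement $g^*$, provided that $\nabla g^*\ne0$ a.e. on $\{0<g^*<\sup g\}$. Applying it to $(\Gamma(|f|)-\delta)_+$ for all $\delta>0$ gives the last claim.
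\end{proof}

\begin{proposition}\label{prop-sym}
Every $\phi\in\Gc(\omega)$ belongs to $\Oc(q)$ for a positive ground state $q=q(\rho,z)$ such that $q/G$ is decreasing in $\rho$.
\end{proposition}
\begin{proof}
Let $q(\cdot,z)$ be the symmetric decreasing rearrangement of $|\phi(\cdot,z)|$. Rearrangement is a contraction in $L^2$, so $\|q_z\|_{L^2}\le\|\partial_z|\phi|\|_{L^2}\le\|\partial_z\phi\|_{L^2}$. With Lemma \ref{lem-Erdos}, this gives
\begin{equation}\label{relax}
\tilde H(q):=\int\big((q_\rho+\rho q)_-^2+q_z^2+(\omega+2)q^2\big)\le H_\omega(\phi)=N(q).
\end{equation}

{\bf Step 1. The function $q$ is a ground state.} Let $e$ be the lowest eigenvalue of $T=\Hc+\omega-q^\alpha$, with eigenfunction $w=w(\rho,z)>0$. Consider the closed cone of functions $g(\rho,z)\ge0$ in $L^2$ such that $g/G$ is nonincreasing in $\rho$. It is invariant under multiplication by $e^{tq^\alpha}$. It is also invariant under $e^{-t\Hc}$: in the variable $y$, the operator $G^{-1}e^{-t\Hc}G$ acts as a Gaussian convolution followed by a dilation. By Trotter's formula, the cone is invariant under $e^{-t(T-e)}$. Letting $t\to\infty$, we see that it contains $w$. Thus $\ell:=w_\rho/w+\rho\le0$.

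Let $f=\eta q$, where $\eta\geq0$ is a radial cutoff. We test $Tw=ew$ with $f^2/w$ and use $-\int2\rho ff_\rho=2\int f^2$. The result is
\[
e\int f^2=\int\Big(2f\ell(f_\rho+\rho f)-f^2\ell^2+2f\frac{w_z}wf_z-f^2\frac{w_z^2}{w^2}+(\omega+2-q^\alpha)f^2\Big)\le\tilde H(f)-\int q^\alpha f^2,
\]
where we used $f\ell\le0$. Letting $\eta\to1$ and using \eqref{relax}, we obtain $eM(q)\le\tilde H(q)-N(q)\le0$. On the other hand, $\|q\|_{L^{\alpha+2}}^\alpha=\Lambda(\omega)$, so H\"older's inequality gives
\[
eM(w)=H_\omega(w)-\int q^\alpha w^2\ge\big(\Lambda(\omega)-\|q\|^\alpha_{L^{\alpha+2}}\big)\|w\|^2_{L^{\alpha+2}}=0 .
\]
Hence $e=0$, equality holds in \eqref{relax}, and $w$ is a multiple of $q$ by the equality case of H\"older's inequality. So $q$ is a positive ground state.

The function $k=q/G$ satisfies $k_\rho\le0$ and $-\Delta k+2\rho k_\rho+(\omega+2)k=G^\alpha k^{\alpha+1}$. Suppose that $k_\rho=0$ at a point with $\rho>0$. This point is a maximum of $k_\rho$, while differentiating the equation gives $-\Delta k_\rho=-\alpha\rho G^\alpha k^{\alpha+1}<0$ there. This is absurd, so $q_\rho+\rho q<0$ for $\rho>0$.

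{\bf Step 2. The equality case.} By Lemma \ref{lem-Erdos}, $|\phi|(y,z)=q(y-c(z),z)$ for almost every $z$. Here $c(z)=\int y|\phi|^2dy/\int q^2dy$ is locally absolutely continuous, because $\rho\phi\in L^2$. Consequently,
\[
\|\partial_z|\phi|\|_{L^2}^2=\|q_z\|_{L^2}^2+\frac12\int|c'(z)|^2q_\rho^2\,dx .
\]
Equality in \eqref{relax} forces $c$ to be constant. After a magnetic translation, we have $|\phi|=q>0$. As $\phi$ is $C^1$, we can write $\phi=qe^{i\theta}$ with $\theta\in C^1(\R^3)$. Since $\int q^2A\cdot\nabla\theta=\int q^2\partial_\vartheta\theta=0$, we get $H_\omega(\phi)=H_\omega(q)+\int q^2|\nabla\theta|^2$. Hence $\theta$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-unique}]
{\bf Step 1. Items (1) and (3).} Let $u\in X_s$ be a positive ground state. The second variation of the quotient defining $\Lambda(\omega)$ shows that $L\ge0$ on $\{u^{\alpha+1}\}^\perp$. Since $\scal{Lu,u}<0$, $u$ is an index one solution.

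Now let $q$ be as in Proposition \ref{prop-sym}. We use the reflection argument of \cite{Lopes}. Translate in $z$ so that the plane $z=0$ bisects $\int q^{\alpha+2}$, and set $q^\pm(y,z)=q(y,\pm|z|)$. Then $N(q^\pm)=N(q)$ and $H_\omega(q^+)+H_\omega(q^-)=2H_\omega(q)$. So $q^\pm$ are positive ground states in $X_s$. By Proposition \ref{prop-unique}, both equal the unique index one solution, which we call $\phi_\omega$. Hence $q=\phi_\omega$, which proves (1). The monotonicity and (3) follow from Lemma \ref{lem-mono} and Proposition \ref{prop-unique}.

{\bf Step 2. Item (2).} Write $u=\phi_\omega$. A function $w_1+iw_2$ lies in the kernel when $Lw_1+2\partial_\vartheta w_2=0$ and $L_-w_2-2\partial_\vartheta w_1=0$. We expand in Fourier series in $\vartheta$. Each mode of an element of $H^1_A$ lies in $X+iX$. By Proposition \ref{prop-nondeg}, the mode $0$ contributes exactly $u_z$ and $iu$.

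The modes $\pm m$, $m\ge1$, give two copies of the system
\begin{equation}\label{sys}
L^{(m)}f=2mg,\qquad L_-^{(m)}g=2mf .
\end{equation}
They correspond to $f\cos m\vartheta-ig\sin m\vartheta$ and to its rotation by $\frac\pi{2m}$. These functions are orthogonal to $u^{\alpha+1}$, so the minimality of $u$ implies
\[
\scal{L^{(m)}f,f}+\scal{L^{(m)}_-g,g}-4m\scal{f,g}\ge0\qquad\text{for all }f,g.
\]
Therefore, if $(f,g)\ne0$ solves \eqref{sys}, then so does $(|f|,|g|)$, and $|f|>0$ for $\rho>0$ by the strong maximum principle. In particular, the space of solutions has dimension at most one.

Let $f_0=-\rho^{m-1}u_\rho$, $g_0=\rho^mu$ and $Y=u_{\rho\rho}-u_\rho/\rho-\rho^2u$. A direct computation gives
\begin{equation}\label{super}
L^{(m)}f_0=2mg_0+2(m-1)\rho^{m-2}Y,\qquad L_-^{(m)}g_0=2mf_0 .
\end{equation}
For $m=1$, the pair $(f_0,g_0)$ solves \eqref{sys} and yields the two transverse magnetic translations. Next, $Y\cos2\vartheta=(\partial_1^2-\partial_2^2)u-(x_1^2-x_2^2)u$. Differentiating \eqref{conf} twice, we find
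\[
L^{(2)}Y=\alpha(\alpha+1)u^{\alpha-1}u_\rho^2+\alpha\rho^2u^{\alpha+1}>0\qquad(\rho>0).
\]
Since $L^{(2)}\ge0$, testing with $Y_-$ gives $Y\ge0$, and clearly $Y\not\equiv0$. If \eqref{sys} had a non-zero solution for some $m\ge2$, pairing \eqref{super} with $(|f|,|g|)$ would give $\int\rho^{m-2}Y|f|=0$. This is a contradiction, and the proof is complete.
\end{proof}

\section{Uniqueness and stability of normalized standing waves}\label{S5}

Write $\mathsf m(\omega)=M(\phi_\omega)$, so that $d'=\mathsf m/2$. The function $v=\partial_\omega\phi_\omega\in X_s$ satisfies $Lv=-\phi_\omega$, and $\mathsf m'=2\scal{\phi_\omega,v}$. By \eqref{limQ},
\begin{equation}\label{mass-inf}
\mathsf m(\omega)=\omega^{\frac2\alpha-\frac32}\big(M(Q)+o(1)\big)\quad\text{as }\omega\to\infty .
\end{equation}
The behavior at the other endpoint is contained in \cite{Zhong}. We include a short proof.

\begin{lemma}\label{lem-edge}
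Let $0<\alpha<4$. As $\omega\to-2$, we have $d(\omega)\to0$ and $\mathsf m(\omega)\to0$. Moreover, $\mathsf m'(\omega)>0$ for $\omega$ close to $-2$.
\end{lemma}
\begin{proof}
Let $\eps=\omega+2\le1$. The test function $G(y)e^{-\eps z^2}$ gives $d(\omega)\le C\eps^{2/\alpha+1/2}$. By \eqref{MN}, $\mathsf m(\omega)\le C\eps^{2/\alpha-1/2}\to0$. Set
\[
U=\eps^{-1/\alpha}\phi_\omega(y,z/\sqrt\eps),\qquad V=\eps^{1-1/\alpha}v(y,z/\sqrt\eps),\qquad\Tc=\eps^{-1}(-\Delta_y+\rho^2-2)-\partial_z^2+1\ge\tfrac12\Hc .
\]
Then $\Tc U=U^{\alpha+1}$ and $(\Tc-(\alpha+1)U^\alpha)V=-U$. If $\scal{\Tc f_\eps,f_\eps}$ is bounded, then every weak limit of $f_\eps$ in $X$ is $G(y)$ times a function of $z$.

The bound on $d$ shows that $\scal{\Tc U,U}=N(U)$ is bounded. Arguing as in Step 2 of Proposition \ref{prop-unique}, we get $U\to GR$ in $L^2\cap L^{\alpha+2}$. Here $R(z)$ is the even positive solution in $H^1(\R)$ of $-R''+R=c_\alpha R^{\alpha+1}$, with $c_\alpha=\int G^{\alpha+2}dy/\int G^2dy$. The kernel of $L_1=-\partial_z^2+1-(\alpha+1)c_\alpha R^\alpha$ is spanned by the odd function $R'$.

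If $\scal{\Tc V,V}$ were unbounded, normalizing $V$ would produce a non-zero even element of $\ker L_1$, as in Step 3 of Proposition \ref{prop-unique}. So it is bounded, and $V\rightharpoonup GW$, where $W$ is the even solution of $L_1W=-R$. This solution is $W=\frac1\alpha R+\frac12zR'$. Thus $\scal{U,V}\to(\frac1\alpha-\frac14)M(GR)>0$.
\end{proof}

\begin{lemma}\label{lem-slope}
If $0<\alpha\le\frac43$, then $\mathsf m'(\omega)>0$ for all $\omega>-2$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem-edge}, it is enough to exclude $\scal{u,v}=0$, where $u=\phi_\omega$. By Proposition \ref{prop-nondeg}, $L$ is bounded below by a positive constant on $L^2_s\cap\xi^\perp$. Therefore
\[
v=-\mu^{-1}\scal{u,\xi}\xi-\int_0^\infty e^{-tL}\big(u-\scal{u,\xi}\xi\big)\,dt .
\]
By Lemma \ref{lem-cone}, $-u\in\mathcal C_\xi$, and hence $F=v/\xi$ is nonincreasing.

Assume that $\scal{u,v}=0$. Then \eqref{id} gives
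\[
2\int\rho^2uv=\scal{\Theta u,v}=-\tfrac12\scal{\psi,Lv}=\tfrac12\scal{\psi,u}=\tfrac12\Big(\frac2\alpha-\frac32\Big)M(u)\ge0 .
\]
Let $\nu$ be the probability measure proportional to $u\xi\,dx$. We have shown that $\int F\,d\nu=0$ and $\Cov_\nu(F,\rho^2)\ge0$. By Lemma \ref{lem-FKG}, $F=F(z)$.

Evaluating $L(\xi F)=-u$ at $z=0$ gives $u/\xi=F''(0)-\mu F(0)$ there. So $\Phi=\xi/u$ is constant on the plane $z=0$. As $\Phi$ is even in $z$ and nonincreasing, we have $\nabla\Phi=0$ and $\Delta\Phi\le0$ on this plane. But
\[
-u\Delta\Phi-2\nabla u\cdot\nabla\Phi=L_-\xi=(\mu+\alpha u^\alpha)\xi,
\]
and the right-hand side is negative for large $\rho$. This is a contradiction.
\end{proof}

To pass from the slope to variational and dynamical statements, we follow ideas of \cite{Shatah,DST}. Extend $d$ by zero on $(-\infty,-2]$. For $f\ne0$, put
\[
\omega_f=\frac{N(f)-\|\nabla_Af\|^2_{L^2}}{M(f)},\qquad g_c(\lambda)=d(\lambda)-\frac{c\lambda}2 .
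\]
Then $H_{\omega_f}(f)=N(f)$. By the definition of $d$,
\begin{equation}\label{dual}
E(f)=\frac\alpha{2(\alpha+2)}N(f)-\frac{\omega_f}2M(f)\ge g_{M(f)}(\omega_f),
\end{equation}
with equality if and only if $\omega_f>-2$ and $f\in\Gc(\omega_f)$.

\begin{lemma}\label{lem-stab}
If $\mathsf m'(\omega)>0$, then $\phi_\omega$ is orbitally stable.
\end{lemma}
\begin{proof}
Let $u_n$ be solutions with $u_n(0)\to\phi_\omega$ in $H^1_A$. For $c=\mathsf m(\omega)$, the function $g_c$ has a strict local minimum at $\omega$, equal to $E(\phi_\omega)$. Fix a small $r>0$. By \eqref{dual} and the conservation laws, the continuous function $t\mapsto\omega_{u_n(t)}$ cannot reach $\omega\pm r$ when $n$ is large. So it tends to $\omega$ uniformly in $t$.

By the identity in \eqref{dual}, $N(u_n(t))$ and $H_\omega(u_n(t))$ then tend to $N(\phi_\omega)$ uniformly in $t$. Hence $u_n$ is global for large $n$. By Proposition \ref{prop-known} and Theorem \ref{theo-unique}, the distance from $u_n(t_n)$ to $\Oc(\phi_\omega)$ tends to zero for every sequence $t_n\geq0$.
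\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-sub}]
The sign of the slope, the range of $\mathsf m$ and the stability follow from Lemmas \ref{lem-edge}--\ref{lem-stab} and \eqref{mass-inf}. If $c=\mathsf m(\omega)$, then $\omega$ is the only minimum point of $g_c$ on $\R$. By \eqref{dual}, $\Mc(c)=\Gc(\omega)=\Oc(\phi_\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-super}]
The stability statement follows from Lemmas \ref{lem-edge} and \ref{lem-stab}.

For the instability, we work in the invariant subspace $X_s+iX_s$. There, $S''_\omega(\phi_\omega)=L\oplus L_-$ has one simple negative eigenvalue and kernel $\R i\phi_\omega$, and the rest of its spectrum is positive and bounded away from zero. Under these conditions, $d''(\omega)<0$ implies instability modulo phase shifts, by the theorem of Grillakis, Shatah and Strauss \cite{GSS}. If an even function is within $\eps$ of $e^{i\theta}\tau_a\phi_\omega$, then $\|\phi_\omega(\cdot+a)-\phi_\omega(\cdot-a)\|_{L^2}\le2\eps$, so $a\to0$ as $\eps\to0$. Thus the instability persists modulo magnetic translations.

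Finally, choose $\delta>0$ such that $\mathsf m'>0$ on $(-2,-2+\delta]$. For small $c$, there is a unique $\omega$ in this interval with $\mathsf m(\omega)=c$. It is the only minimum point of $g_c$ on $(-\infty,-2+\delta]$. Moreover, $\|\nabla_A\phi_\omega\|^2_{L^2}=N(\phi_\omega)-\omega c\le m$ if $c$ is small. Let $M(f)=c$ and $\|\nabla_Af\|^2_{L^2}\le m$. The Gagliardo--Nirenberg and diamagnetic inequalities give
\[
N(f)\le\eta\|\nabla_Af\|^2_{L^2},\qquad\eta=Cm^{\frac{3\alpha-4}4}c^{\frac{4-\alpha}4}.
\]
Since $\|\nabla_Af\|^2_{L^2}\ge2c$, we get $\omega_f\le-2(1-\eta)<-2+\delta$ for small $c$. Now \eqref{dual} yields $\Mc^m(c)=\Oc(\phi_\omega)$.
\end{proof}

\section{Global existence and finite time blow-up}\label{S6}

Let $\gamma=\frac{3\alpha}4>1$, $n(f)=\frac{N(f)}{\alpha+2}$, $B(f)=\|\rho f\|^2_{L^2}$ and
\[
P(f)=\|\nabla f\|^2_{L^2}-B(f)-2\gamma n(f).
\]
A solution with data in $\Sigma$ remains in $\Sigma$, conserves $E_0$, and satisfies the virial identity
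\begin{equation}\label{virial}
\frac{d^2}{dt^2}\|xu(t)\|^2_{L^2}=8P(u(t)),
\end{equation}
see \cite{Ribeiro,KL} and \cite[Lemmas 1.4 and 3.1]{Dinh}. For $s>0$, set $f_s=s^{3/4}f(\sqrt s\,\cdot)$ and
\[
e_f(s)=E_0(f_s)=\frac s2\|\nabla f\|^2_{L^2}+\frac{B(f)}{2s}-s^\gamma n(f).
\]
Then $e_f'(1)=\frac12P(f)$.

Fix $\omega\ge\omega_0$ and $\phi=\phi_\omega$. By \eqref{poho}, we have $\omega M(\phi)+2B(\phi)=\frac{4-\alpha}2n(\phi)$. Together with $H_\omega(\phi)=N(\phi)$, this gives $P(\phi)=0$. Since $\phi/G$ is decreasing in $\rho$ and $\int\rho^2G^2dy=\int G^2dy$, Chebyshev's inequality gives $B(\phi)\le M(\phi)$. Therefore
\[
\frac{4-\alpha}2n(\phi)\ge(\omega_0+2)B(\phi)\ge\frac{4-\alpha}{2\gamma(\gamma-1)}B(\phi),
\]
that is,
\begin{equation}\label{cond}
B(\phi)\le\gamma(\gamma-1)n(\phi).
\end{equation}
Also, $E_0(f)\ge E(|f|)$ for $f\in\Sigma$. So the definition of $\Lambda(\omega)$ shows that
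\begin{equation}\label{barrier}
M(f)=M(\phi)\ \text{ and }\ N(f)=N(\phi)\quad\Longrightarrow\quad E_0(f)\ge E(\phi).
\end{equation}

The next lemma adapts an argument of M. Ohta \cite{Ohta}, also used in \cite[Lemma 5.6]{Dinh}. We need no assumption on the angular momentum of $f$ or on the sign of $P(f)$.

\begin{lemma}\label{lem-key}
Let $f\in\Sigma$ satisfy $M(f)=M(\phi)$, $N(f)>N(\phi)$ and $E_0(f)<E(\phi)$. Then
\[
P(f)\le2\big(E_0(f)-E(\phi)\big).
\]
\end{lemma}
\begin{proof}
If $B(f)\ge B(\phi)$, then
\[
E_0(f)-\tfrac12P(f)=B(f)+(\gamma-1)n(f)\ge B(\phi)+(\gamma-1)n(\phi)=E(\phi).
\]
Otherwise, define $s_0\in(0,1)$ by $s_0^\gamma n(f)=n(\phi)$. By \eqref{barrier}, $e_f(s_0)\ge E(\phi)$. By \eqref{cond}, $B(f)\le\gamma(\gamma-1)s_0^\gamma n(f)$. Since $s^{\gamma-2}\ge s_0^{\gamma-1}$ on $[s_0,1]$, we have
\[
\int_{s_0}^1(s-s_0)e_f''(s)\,ds\le B(f)\frac{(1-s_0)^2}{2s_0}-\gamma(\gamma-1)n(f)s_0^{\gamma-1}\frac{(1-s_0)^2}2\le0 .
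\]
Taylor's formula now gives $(1-s_0)e_f'(1)\le e_f(1)-e_f(s_0)\le E_0(f)-E(\phi)<0$. The claim follows, because $0<1-s_0<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-dyn}]
By \eqref{barrier} and the conservation of $M$ and $E_0$, the quantity $N(u(t))-N(\phi)$ never vanishes. If it is negative, then $u(t)$ is bounded in $H^1_A$ by the conservation of $E$, and the solution is global. If it is positive, then Lemma \ref{lem-key} and \eqref{virial} give
\[
\frac{d^2}{dt^2}\|xu(t)\|^2_{L^2}\le16\big(E_0(u_0)-E(\phi)\big)<0 .
\]
So the solution blows up in finite time.

Next, $e_\phi'(1)=0$, and \eqref{cond} gives $e_\phi''(s)<0$ for $s>1$. Hence the dilates $s^{3/4}\phi(\sqrt s\,\cdot)$, $s>1$, satisfy the assumptions of (2). They converge to $\phi$ in $\Sigma$ as $s\to1$, which proves the strong instability.

Finally, $P(\phi)=0$ gives $\|\nabla\phi\|^2_{L^2}>2\gamma n(\phi)$. So the function $s\mapsto\frac s2\|\nabla\phi\|^2_{L^2}-s^\gamma n(\phi)$ attains its maximum at some $s_1>1$. This maximum is less than $e_\phi(s_1)$, and $e_\phi(s_1)<E(\phi)$. By the sharp Gagliardo--Nirenberg inequality, whose optimizer is $Q$, the maximum is at least $E^0(Q)M(Q)^{\sigma_c}M(\phi)^{-\sigma_c}$. This proves \eqref{better}.
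\end{proof}

\end{document}
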